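\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[de]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Div}{Div}
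\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title{Uniform exponential growth for groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a variety over a field of characteristic zero, and let $G$ be a finitely generated group of birational transformations of $X$ which is not virtually nilpotent. We find an integer $N$ such that, for every finite generating set of $G$, two words of length at most $N$ freely generate a semigroup. In particular, $G$ has uniform exponential growth. This extends the theorem of Eskin, Mozes and Oh from linear groups to Cremona groups of arbitrary rank.
\end{abstract}

\section*{Introduction}

Gromov asked in 1981 whether the growth rate of a group of exponential growth stays away from $1$ when the generating set varies \cite{Gro81}. Wilson showed that this fails in general \cite{Wil04}. It holds for hyperbolic groups (Koubi \cite{Kou98}), solvable groups (Osin \cite{Osi03}), linear groups in characteristic zero (Eskin, Mozes and Oh \cite{EMO05}, with refinements in \cite{BG08,Bre08}), and subgroups of mapping class groups (Mangahas \cite{Man10}). Throughout the paper, generating sets are finite, symmetric, and contain the identity.

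\begin{de}
A finitely generated group has \emph{uniform exponential growth} if $\inf_S\lim_n|S^n|^{1/n}>1$, where $S$ ranges over its generating sets.
\end{de}

We are concerned with the group $\Bir(X)$ of birational transformations of a variety $X$. Its finitely generated subgroups need not be linear \cite{Cor13}. For surfaces, their structure is described by Lamy \cite{Lam01}, Cantat \cite{Can11} and Urech \cite{Ure21}, who used actions on hyperbolic spaces to prove the Tits alternative. In higher dimension, the literature treats particular subgroups, such as the tame automorphism group of affine $3$-space (Lamy and Przytycki \cite{LP22}), biregular automorphisms of projective varieties (Zhang \cite{Zha09}), and polycyclic groups (Golota \cite{Gol26}). Our main result answers Gromov's question in every dimension.

\begin{theo}\label{main}
Let $X$ be a variety over a field of characteristic zero, and let $G\subseteq\Bir(X)$ be a finitely generated group which is not virtually nilpotent.\\
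Then there exists $N$ such that for every generating set $S$ of $G$, two elements of $S^N$ freely generate a semigroup. In particular, $G$ has uniform exponential growth.
\end{theo}

The integer $N$ depends on $G$, and our proof does not compute it.

We now outline the argument, which is modelled on Horbez's proof of the Tits alternative for outer automorphism groups of free products \cite{Hor14}. In that proof, a stationary measure on a compact space of trees is sent equivariantly to a countable set built from free factors. The maximum principle \cite{Bal89} then gives a finite orbit, and an induction can start. We replace trees by nef divisor classes, and free factors by the flats of a matroid defined by the vanishing of intersection numbers. The only property of these numbers that is needed is the Hodge index theorem, so we can work over any real closed field. This allows us to treat a whole sequence of generating sets at once. The outcome (Theorem \ref{dichotomy}) is that either short words generate a free group, or suitable short commutators almost fix a nef and big class.

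The second ingredient is a Margulis lemma (Theorem \ref{margulis}). If finitely many transformations of a uniruled variety almost fix a nef and big class, then they preserve a fibration, and they act by pseudo-automorphisms on a model of its generic fibre with bounded Picard number. This rests on Birkar's boundedness theorems. Finally, the structures attached to short commutators stabilize as we add conjugates. They are therefore preserved by all of $G$, and we conclude by induction on the dimension.

Several other ideas are borrowed. The inequalities of Section \ref{sec-ineq} are the reverse Khovanskii--Teissier inequalities, in the setting of Lorentzian polynomials \cite{BH20,HX24}. Lemmas \ref{free} and \ref{drift} adapt Xie's recursive inequalities \cite{Xie24} from the iterates of one map to arbitrary words. Lemma \ref{bochi} is an analogue of Bochi's inequality \cite{Boc03}, and Proposition \ref{irreducible} is an analogue of Furstenberg's theorem on Lyapunov exponents. Section \ref{sec-3} follows Birkar's strategy for bounding rationally connected Calabi--Yau pairs \cite{Bir23}, with the form of the canonical bundle formula used by Fujino and Mori \cite{FM00}. The use of a Margulis lemma for uniform growth comes from \cite{BCG11,BF21}, and the action on divisors from \cite{CC19,LU21}.

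Section \ref{sec-1} collects background material. Sections \ref{sec-2} and \ref{sec-3}, which are independent of each other, establish the two ingredients. Section \ref{sec-4} contains the induction, and Section \ref{sec-5} gives applications.

\section{Review}\label{sec-1}

\subsection{Slow groups and their limits}

We call a finitely generated group $G$ \emph{slow} if it has generating sets $S_i$ such that no two elements of $S_i^i$ freely generate a semigroup. Slowness passes to quotients. It also passes to any subgroup $G_0$ of finite index $n$, because $S_i^{2n}\cap G_0$ generates $G_0$.

\begin{theo}(Osin \cite{Osi03}, Breuillard \cite{Bre07})\label{solvable}
Every slow virtually solvable group is virtually nilpotent.
\end{theo}

\begin{theo}(Breuillard \cite{Bre08})\label{linear}
For every $n$ there is $N$ with the following property. For every field $K$ and every finite symmetric set $T\subseteq\GL_n(K)$ containing $1$, either $\langle T\rangle$ is virtually solvable, or two elements of $T^N$ freely generate a free group.
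\end{theo}

In particular, slow linear groups are virtually nilpotent.

Let $G$ be slow, with generating sets $S_i$ as above. Fix a nonprincipal ultrafilter on $\mathbb{N}$; \emph{almost surely} refers to it. Let $B_n$ be the ultraproduct of the sets $S_i^n$, and let $G^*:=\bigcup_nB_n$, a subgroup of the ultrapower of $G$. For a subgroup $M\subseteq G$, let $M^*$ consist of those $g\in G^*$ with $g_i\in M$ almost surely. A finite set $T\subseteq G^*$ is represented by sets $T_i\subseteq G$ of bounded cardinality and bounded word length. We write $\Lambda_i(T):=\langle T_i\rangle$.

Let $\cN$ be a normal subgroup of $G^*$. Let $\iota$ be an integer-valued invariant of the groups $\Lambda_i(T)$ with $T\subseteq\cN$, which is bounded and nondecreasing under inclusion. We say that $T$ is \emph{saturated} for $\iota$ if it maximizes the almost sure value of $\iota(\Lambda_i(T))$. Every finite subset of $\cN$ containing a saturated set is saturated. If $T$ is saturated and $\Lambda=\Lambda_i(T)$, then almost surely
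\begin{equation}\label{saturated}
\iota(\langle\Lambda,s\Lambda s^{-1}\rangle)=\iota(\Lambda)\qquad\text{for all }s\in S_i.
\end{equation}
Indeed, a sequence of counterexamples would define $s\in B_1$, and $T\cup sTs^{-1}$ would contradict maximality.

\begin{lemma}\label{limit-nilpotent}
If $G^*$ is virtually nilpotent, then so is $G$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the largest nilpotent normal subgroup of $G^*$, of class $c$. Choose coset representatives $r_1=1,r_2,\dots,r_J$ in some $B_n$. An element lies in $\Phi$ if and only if all commutators of length $c+1$ in its conjugates are trivial. Hence each coset of $\Phi$ meets $B_{2n+1}$ in a countable intersection of internal sets. There are finitely many cosets, so by countable saturation $\Phi\cap B_{2n+1}$ is internal, represented by sets $Y_i$. Almost surely, $\langle Y_i\rangle$ is nilpotent, and $r_jS_i\subseteq\bigcup_lY_ir_l$ for all $j$. Thus $\langle Y_i\rangle$ has index at most $J$ in $G$.
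\end{proof}

\begin{lemma}\label{semilinear}
Let $K$ be a finitely generated field of characteristic zero. Let $G$ be a slow group of semilinear automorphisms of $K^n$, whose image in $\Aut(K)$ is virtually nilpotent. Then $G$ is virtually solvable.
\end{lemma}

\begin{proof}
Passing to a finite index subgroup, we can assume that a term $M$ of the lower central series of $G$ lies in $\GL_n(K)$. Let $\mathbb{G}$ be the quotient of the Zariski closure of $M$ by its solvable radical. The group $G$ acts on $\mathbb{G}$.

For finite $T\subseteq M^*$, the group $\Lambda_i(T)$ is almost surely virtually solvable by Theorem \ref{linear}. Take $T$ saturated for the dimension of the Zariski closure in $\mathbb{G}$. By \eqref{saturated}, the identity component of this closure is normalized by $G$, hence by $\mathbb{G}$. It is solvable, so it is trivial. Thus every $\Lambda_i(T)$ almost surely has finite image in $\mathbb{G}(K)$. These images have bounded order, because $K$ is finitely generated.

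Now take $T$ saturated for this order. Almost surely, the image of $\Lambda_i(T)$ is normalized by $G$, and contains the images of the iterated commutators of $S_i$ that normally generate $M$. So $M$ has finite image in $\mathbb{G}$. Hence $M$ and $G$ are virtually solvable.
\end{proof}

\subsection{b-divisors and covering curves}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic zero. A \emph{model} is a normal projective variety $Y$ birational to $X$, and $\Div(Y)$ is its set of prime divisors. A \emph{divisor over $X$} is a prime divisor on some model, identified with its valuation. A subfield of $k(X)$ is \emph{closed} if it is algebraically closed in $k(X)$. A \emph{fibration} is a rational map defined by a closed subfield containing $k$.

A \emph{b-divisor} $\bD$ assigns a rational number $\bD(E)$ to every divisor $E$ over $X$, and has a trace $D_Y$ of finite support on each model $Y$. It is \emph{pseudoeffective} if its traces on smooth models are. We denote by $\bK$ a canonical b-divisor. A $\Q$-Cartier divisor $D$ on a model determines a \emph{Cartier} b-divisor $\ol D$, which is called nef, big or semiample if $D$ is. If $\bP$ is nef and Cartier and $Y$ is $\Q$-factorial, the negativity lemma gives $\bP\le\ol{P_Y}$.

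A \emph{covering curve} $c$ is a smooth projective curve $C$ over an algebraically closed field $\Omega\supseteq k$, together with a $k$-embedding $k(X)\to\Omega(C)$ whose image is not contained in $\Omega$. In other words, it is the generic member of a family of curves that dominates $X$. For $p\in C(\Omega)$, the restriction of $\ord_p$ to $k(X)$ is either trivial, or equal to $m_p\ord_{E_p}$ for some divisor $E_p$ over $X$. We set
\[
\bD\cdot c:=\sum_pm_p\bD(E_p).
\]
Only finitely many $E_p$ are exceptional over a given model, since they come from the locus where the evaluation map of the family is not smooth. A model containing every $E_p$ is \emph{adapted} to $c$. On a smooth adapted model $Y$, the curve avoids all closed $k$-subsets of codimension at least $2$, and $\bD\cdot c$ is the usual degree of $D_Y$ on $C$. Birational maps act on covering curves, and $\bD\cdot gc=g^*\bD\cdot c$. In particular $\bK\cdot gc=\bK\cdot c$.

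The functions that are constant along $c$ form the closed subfield $k(X)\cap\Omega$. A set of covering curves is \emph{connecting} if these subfields intersect in $k$. In this case, a subset of at most $\dim X$ curves is already connecting.

\begin{lemma}\label{chains}
Let $c_1,\dots,c_s$ be connecting, and let $\gamma$ be a covering curve. Then there is $C$ such that $\bx\cdot\gamma\le C\sum_l\bx\cdot c_l$ for every nef Cartier b-divisor $\bx$.
\end{lemma}

\begin{proof}
Enlarge $\Omega$, and let $p\in X(\Omega)$ be generic over a field of definition of $\gamma$. By the standard construction of quotients by covering families \cite[IV.4]{Kol96}, the point $p$ is joined to the generic point of $\gamma$ by a chain of generic members of the families $c_l$, which meet at points that are generic over $k$.

Spread this chain out over a finite cover $\Gamma$ of $\gamma$. We get maps $\gamma_0,\dots,\gamma_r:\Gamma\to X_\Omega$, each dominating $X$ over $k$, where $\gamma_0$ is constant and $\gamma_r$ covers $\gamma$. For each $j\ge1$, we also get a smooth projective surface $Y_j\to\Gamma$ with a rational map to $X_\Omega$. Its generic fibre $f$ is a generic member of some family $c_l$, and it has two sections $\sigma,\sigma'$ inducing $\gamma_{j-1},\gamma_j$.

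Choose a model $Y$ adapted to all these curves, and blow up $Y_j$ so that it maps to $Y_\Omega$. The images of $\sigma,\sigma',f$ avoid the subset of $Y$, of codimension at least $2$, over which $\bx\ne\ol{x_Y}$. So the pullback of $\bx$ has a nef trace $y$ on $Y_j$ with $y\cdot\sigma=\bx\cdot\gamma_{j-1}$, $y\cdot\sigma'=\bx\cdot\gamma_j$ and $y\cdot f=\bx\cdot c_l$. For $a$ large, $\sigma+af$ is big, so some multiple of it exceeds $\sigma'$ by an effective class. This bounds $\bx\cdot\gamma_j$ by a multiple of $\bx\cdot\gamma_{j-1}+\bx\cdot c_l$, and the lemma follows by induction on $j$.
\end{proof}

\subsection{Tools from birational geometry}\label{sec-tools}

Given a model $W$ of dimension $n$ with a very ample divisor $H$, we write $\deg D:=D\cdot H^{n-1}$. Adjunction on a curve section gives $\deg(-K_W)\le(n-1)H^n+2$. If $D$ is effective of degree at most $t$, then a general projection shows that $tH-D$ is $\Q$-linearly equivalent to an effective divisor. Log discrepancies are denoted by $a(E;W,\Delta)$. We will use the following results.

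\begin{itemize}
\item[(B1)] \cite{BCHM10} Let $(Y,\Delta)$ be $\Q$-factorial klt and projective over $U$, with $\Delta$ big and $K_Y+\Delta$ pseudoeffective over $U$. Then a minimal model program ends with a model on which $K+\Delta$ is semiample over $U$. The pseudoeffective threshold of a big $\Q$-boundary is rational. Any set of exceptional divisors of log discrepancy less than $1$ over a klt pair can be extracted on a $\Q$-factorial model.

\item[(B2)] \cite[Theorem 1.8]{Bir21} Let $(W,\Delta)$ be projective and $\epsilon$-lc of dimension $n$, with $H^n\le r$ and $\deg\Delta\le r$. Then there is $C=C(n,r,\epsilon)$ such that $\ord_E(Q)\le C\deg(Q)\,a(E;W,\Delta)$ for all effective $\Q$-Cartier divisors $Q$ and all $E$.

\item[(B3)] \cite[Theorems 1.2 and 1.3]{Bir22} Let $(Y,\Delta)$ be projective and $\epsilon$-lc of dimension $n$. Let $h:Y\to U$ be a contraction, possibly birational or constant, with $-K_Y$ big over $U$. Assume that $K_Y+\Delta\sim_\Q t\,h^*H_U$, where $t<1$, and $H_U$ is very ample with $H_U^{\dim U}\le r$. Then $Y$ has a very ample divisor $H$ such that $H^n$, the Picard number of $Y$, and the degree of the sum of the components of $\Delta$ with coefficient at least $1/2$, are bounded in terms of $n,r,\epsilon$.

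\item[(B4)] \cite[Theorem 1.1]{Bir23} Let $(Y,\Delta)$ be $\epsilon$-lc of dimension $n$. Let $h:Y\to U$ be a contraction with $K_Y+\Delta\sim_\Q0$ and $-K_Y$ big over $U$. Then the log canonical threshold of the pullback of a prime divisor $P\subseteq U$, over the generic point of $P$, is at least some $\epsilon'(n,\epsilon)>0$.

\item[(B5)] \cite[Theorem 1.4]{Fil20} Let $(Y,B+M)$ be a projective generalized klt pair with rational coefficients, and let $f:Y\to Z$ be a contraction with $K_Y+B+M\sim_\Q f^*D$. Then $\ol D-\bK_Z$ is the sum of the discriminant b-divisor and a nef Cartier b-divisor.

\item[(B6)] \cite[Theorem 1.1]{Fuj17} Let $\pi:Y\to Z$ be a contraction of smooth projective varieties, with $(Y,\Delta)$ klt. Then $\pi_*\mathcal{O}(m(K_{Y/Z}+\Delta))$ is weakly positive for all sufficiently divisible $m$.

\item[(B7)] (Diskant's inequality \cite[Theorem F]{BFJ09}) For all $d$ and $\epsilon>0$ there is $\eta>0$ with the following property. If $\alpha,\beta$ are nef and big classes in dimension $d$, with $\alpha^d=\beta^d$ and $\alpha^{d-1}\beta\le(1+\eta)\alpha^d$, then $(1+\epsilon)\alpha-\beta$ is pseudoeffective.

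\item[(B8)] \cite[Section 4 and Theorem 1.4]{PS14}, \cite{Bir21} A non-uniruled variety has a $\Q$-factorial quasi-minimal model, and any two such models are isomorphic in codimension one. If $F$ is a variety over a finitely generated field of characteristic zero, then the finite subgroups of $\Bir(F)$ have bounded order.
\end{itemize}

A subgroup of $\Bir(X)$ is \emph{bounded} if its elements have bounded degree. By Weil's regularization theorem, its Zariski closure is then an algebraic group acting faithfully on a variety birational to $X$; see \cite[Section 2]{Can14}. The rank of a connected algebraic group acting faithfully on a $d$-dimensional variety is at most $d$. If the group is solvable, its derived length is at most $2d+1$ \cite{ET79}. If the variety is not uniruled, the group is an abelian variety.

\section{A dichotomy for Lorentzian actions}\label{sec-2}

\subsection{Definitions and basic inequalities}\label{sec-ineq}

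Let $R$ be a real closed field, let $m\ge1$, and let $\kappa:=2^{m^2}$.

\begin{de}
A \emph{Lorentzian action} of degree $m$ of a group $\Gamma$ is a linear action on an $R$-vector space $V$, which preserves a convex cone $\cC$ spanning $V$ and a nonzero symmetric $m$-linear form $(x_1\cdots x_m)$, such that
\begin{itemize}
\item the form is nonnegative on $\cC^m$, and
\item for all $z_3,\dots,z_m\in\cC$, the bilinear form $q(x,y)=(x\cdot y\cdot z_3\cdots z_m)$ is not positive definite on any plane.
\end{itemize}
A \emph{base point} is an element $L\in\cC$ with $L^m>0$.
\end{de}

By the Hodge index theorem, the action of $\Bir(X)$ on numerical classes of Cartier b-divisors, with the nef cone, is Lorentzian of degree $\dim X$.

\begin{lemma}
For $M,x_i,y_j\in\cC$, we have
\begin{equation}\label{rKT}
(x_1\cdots x_k\cdot y_1\cdots y_{m-k})\,(M^m)\le\kappa\,(x_1\cdots x_k\cdot M^{m-k})\,(y_1\cdots y_{m-k}\cdot M^k).
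\end{equation}
\end{lemma}

\begin{proof}
We can assume that $M^m>0$. Adding a small multiple of $M$ to each variable, we can also assume that all products are positive. Let $q$ be as in the definition, with $q(M,M)>0$. For $x,y\in\cC$, write $x=\alpha M+x'$ and $y=\beta M+y'$, with $x',y'$ orthogonal to $M$. The form $q$ is negative semidefinite on $M^\perp$, and $q(x,x),q(y,y)\ge0$. So $|q(x',y')|\le\alpha\beta\,q(M,M)$, whence
\[
q(x,y)\,q(M,M)\le2\,q(x,M)\,q(y,M).
\]
The numbers $u_{i,j}=(x_1\cdots x_i\cdot y_1\cdots y_j\cdot M^{m-i-j})$ therefore satisfy $u_{i+1,j+1}u_{i,j}\le2u_{i+1,j}u_{i,j+1}$. Multiply these inequalities over $i<k$ and $j<m-k$.
\end{proof}

A \emph{test functional} is a map $\varphi(x)=(x\cdot y_2\cdots y_m)$ with $y_j\in\cC$. We write $x\le y$ if $\varphi(x)\le\varphi(y)$ for all test functionals. This preorder is $\Gamma$-invariant, and products of elements of $\cC$ are monotone for it. The case $k=1$ of \eqref{rKT} is Siu's inequality: for $x\in\cC$ and every base point $M$,
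\begin{equation}\label{siu}
x\le\kappa\,\frac{(x\cdot M^{m-1})}{(M^m)}\,M.
\end{equation}

Given a base point $L$, let $\deg_k(g):=((gL)^k\cdot L^{m-k})/(L^m)$. We call $\deg(g):=\deg_1(g)$ the \emph{degree} of $g$ at $L$. The sequence $\deg_k(g)$ is positive by \eqref{siu}, it is log-concave, and its two extreme terms equal $1$. Together with \eqref{rKT}, this gives
\[
\deg_k(g)\ge1,\qquad\deg(g^{-1})=\deg_{m-1}(g)\le\deg(g)^{m-1},\qquad\deg_k(gh)\le\kappa\deg_k(g)\deg_k(h).
\]
For $b\ge2$ and $x>0$ in $R$, we let $\log_bx:=\inf\{r\in\Q\mid x\le b^r\}\in[-\infty,\infty]$.

\begin{de}
A \emph{Schottky datum} consists of elements $a_1,\dots,a_4\in\Gamma$, a base point $L$, integers $k,n$ with $1\le k<m$, and scalars $t>1$ and $b>2$, with the following property. For all letters $u,v$ among the symbols $a_j^{\pm1}$, with $v\ne u^{\pm1}$, the element $M=t\,u^{-1}L+t^{-1}vL$ satisfies
\[
2\kappa b\,(L\cdot M^{m-1})<(M^m),\qquad t\deg_{k-1}(u)<\deg_k(u),\qquad\deg(u)<b^n.
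\]
\end{de}

The goal of this section is the following dichotomy.

\begin{theo}\label{dichotomy}
For every $m$ there are integers $J,C$ such that, for every Lorentzian action of degree $m$ of a finitely generated group $\Gamma$ over a real closed field, either
\begin{itemize}
\item there is a Schottky datum, or
\item there is a subgroup $\Gamma_0$ of index at most $J$ such that every finite subset of $[\Gamma_0,\Gamma_0]$ has degrees at most $C$ at some base point.
\end{itemize}
\end{theo}

\subsection{Schottky data and random walks}

A rank two free subgroup $\Phi\subseteq\Gamma$ is \emph{expanding at scale $b$} if for some base point and some real number $C$, we have $C^{-1}|w|-C\le\log_b\deg(w)\le C|w|$ for all $w\in\Phi$. Every rank two subgroup of $\Phi$ is then expanding at the same scale.

\begin{lemma}\label{free}
In a Schottky datum, the elements $a_1a_2$ and $a_3a_4$ freely generate an expanding subgroup.
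\end{lemma}

\begin{proof}
Spell a nonempty reduced word $w$ in these two elements as $u_1\cdots u_p$, where the $u_i$ are letters. Then $u_{i+1}\ne u_i^{\pm1}$. Let $L_i=u_1\cdots u_iL$. By \eqref{siu}, we have $2bL_i\le tL_{i-1}+t^{-1}L_{i+1}$ for $0<i<p$. Let $\varphi(x)=(x\cdot L_0^{m-k}\cdot L_1^{k-1})$ and $\alpha_i=t^{-i}\varphi(L_i)$. Then $\alpha_1>\alpha_0>0$ and $2b\alpha_i\le\alpha_{i-1}+\alpha_{i+1}$. By induction, $\alpha_{i+1}\ge b\alpha_i$ for $i\ge1$. So $\varphi(wL)\ge b^{p-1}\varphi(L)$, and \eqref{siu} gives $\deg(w)\ge b^{p-1}/\kappa$. Applying this to the powers of a cyclically reduced word shows that the group is free. The upper bound on degrees follows from submultiplicativity.
\end{proof}

\begin{lemma}\label{drift}
Let $\mu$ be a finitely supported symmetric probability measure on $\Gamma$, such that $\log_b\deg$ is finite on its support. Let $w_n$ be the associated random walk. If $\mathbb{E}\log_b\deg(w_n)$ grows linearly, then there is a Schottky datum.
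\end{lemma}

\begin{proof}
Normalize $L^m=1$. By Kingman's theorem, $\frac1n\log_b\deg_j(w_n)$ converges in probability to some $\ell_j$. The sequence $\ell_j$ is concave, with $\ell_0=\ell_m=0$ and $\ell_1>0$. Let $k$ be the largest index with $\ell_k>\ell_{k-1}$, and choose a rational number $c$ with $0<c<\ell_k-\ell_{k-1}$. Then $\ell'_j:=\ell_j-jc$ satisfies $\ell'_j\le\ell'_k-\gamma$ for all $j\ne k$ and some $\gamma>0$.

Let $a_1,\dots,a_4$ be independent, with law $\mu^{*n}$. Each letter has law $\mu^{*n}$, and each product $uv$ with $v\ne u^{\pm1}$ has law $\mu^{*2n}$. So for some choice of these elements, we have $\log_b\deg_j(u)=n\ell_j+o(n)$ and $\log_b\deg_k(uv)=2n\ell_k+o(n)$. Let $t=b^{cn}$. The inequality $M^m\ge t^{m-2k}\deg_k(uv)$ gives
\[
\log_b(M^m)\ge n(cm+2\ell'_k)-o(n).
\]
By \eqref{rKT}, we have $((u^{-1}L)^{m-1-j}\cdot L\cdot(vL)^j)\le\kappa\deg_{j+1}(u)\deg_j(v)$. Expanding $M^{m-1}$, we get
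\[
\log_b(L\cdot M^{m-1})\le n\max_j(cm+\ell'_j+\ell'_{j+1})+o(n)\le n(cm+2\ell'_k-\gamma)+o(n).
\]
For $n$ large, we obtain a Schottky datum with scalars $t$ and $2b$.
\end{proof}

The simple random walk on a rank two free group has positive speed. So a Schottky datum exists if and only if $\Gamma$ has an expanding subgroup.

\subsection{Choosing the scale}

From now on, $\Gamma$ is generated by a finite set $S$.

\begin{lemma}\label{bochi}
There are a base point and a scalar $b\ge2$ such that $\log_b\deg$ is finite on $\Gamma$, and either $b=2$ or $\log_b\deg$ is unbounded on $\Gamma$.
\end{lemma}

\begin{proof}
Fix a base point $L$, let $p=4\kappa$, and for $t\ge1$ let
\[
A_t:=\sum_{n<p}\ \sum_{w\in S^n}t^{p-n}\,wL.
\]
Let $P(t)$ be the statement that $wL\le A_t$ for all $w\in S^p$. Let $P'(t)$ be the statement that $\kappa(wL\cdot A_t^{m-1})\le(A_t^m)$ for all $w\in S^p$. Then $P'(t)$ implies $P(t)$, and $P(t)$ implies $P'(\kappa t)$. The condition $P'$ is closed and semialgebraic, and it holds for large $t$. Let $b\ge 1$ be minimal such that $P'(b)$ holds, and take $A=A_b$ as base point. We have $sA\le(1+|S^p|)\,bA$ for all $s\in S$. If $b$ is smaller than some integer, we replace it by $2$, and we are done.

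Otherwise, assume towards a contradiction that $\log_b\deg$ is bounded. Then there is an integer $n_1$ with $wL\le b^{n_1}A$ for all $w\in\Gamma$. We will prove $P(\sqrt b)$. This implies $b\le\kappa\sqrt b$, which is absurd.

Let $\varphi$ be a test functional, and let $\alpha_n=\max_{w\in S^n}\varphi(wL)$. We can assume that $\alpha_p>0$. We have $\alpha_n\le b^{n_1+p+1}\alpha_p$ for all $n$. So there is an integer $n_2$ such that for every $t\ge b^{1/4}$, the sequence $t^{-n}\alpha_n$ attains its maximum at an index at most $n_2$. The first such index is nonincreasing in $t$, so it takes the same value $n$ at three consecutive scalars of the form $2^ib^{1/4}$. Let $t\le\sqrt b$ be the middle one. Then $\beta_j:=t^{-j}\alpha_j$ satisfies $\beta_j\le2^{-|j-n|}\beta_n$ for all $j$.

We claim that $n<p$. If not, write $\alpha_n=\varphi(s_1\cdots s_nL)$ with $s_i\in S$. For $0\le j\le p$, let $y_j=t^{-j}s_{n-j+1}\cdots s_nL$, and let $M=\sum_jy_j$. Some $j$ satisfies $(y_j\cdot M^{m-1})\le(M^m)/p$, and so $y_j\le M/4$ by \eqref{siu}. Applying $s_1\cdots s_{n-j}$ and then $\varphi$, we get
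\[
\beta_n\le\frac14\sum_{i=0}^p\beta_{n-j+i}\le\frac34\beta_n,
\]
a contradiction. Hence $n<p$, and $\alpha_p\le t^{p-n}\alpha_n\le\varphi(A_{\sqrt b})$. This proves $P(\sqrt b)$.
\end{proof}

\subsection{Stationary measures}

Fix $L$ and $b$ as in Lemma \ref{bochi}, with $L^m=1$. For $x\in\cC$ and a finite set $E\subseteq\Gamma$, let $\|x\|:=(x\cdot L^{m-1})$ and $x_E:=\sum_{h\in E}hx$. By \eqref{siu}, we have $\|gx\|\le\kappa\deg(g)\|x\|$.

\begin{de}
The action is \emph{irreducible} if there are a finitely supported symmetric probability measure $\mu_0$ and an integer $n$, such that $(x_E^m)\ge b^{-n}\|x\|^m$ for all $x\in\cC$ and all $E\subseteq\operatorname{supp}\mu_0$ with $\mu_0(E)\ge\frac1{2m}$.
\end{de}

\begin{prop}\label{irreducible}
If the action is irreducible and $\log_b\deg$ is unbounded, then there is a Schottky datum.
\end{prop}

\begin{proof}
Let $v\in\Gamma$, and let $x\in\cC$ with $\|x\|=1$. Below, the integers $n_j$ do not depend on $v$ or $x$. If $\mu_0(E)\ge\frac1{2m}$, then \eqref{siu} gives $L\le b^{n_1}x_E$, so $\deg(v)\le b^{n_1}\sum_{h\in E}\|vhx\|$. Therefore $\|vhx\|\ge b^{-n_2}\deg(v)$ for all $h$ outside a set of $\mu_0$-measure less than $\frac1{2m}$. For all $h$ in the support of $\mu_0$, we have $\|vhx\|\ge b^{-n_3}\deg(v)^{1-m}$. If $h,h'$ are independent with law $\mu_0$, it follows that
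\[
\mathbb{E}\log_b\|h'vhx\|\ge\tfrac12\log_b\deg(v)-n_4.
\]
Choose $u$ so that the right-hand side is at least $1$ for $v=u$ and for $v=u^{-1}$. Let $\mu$ be the law of $h'u^{\pm1}h$, where the sign is chosen uniformly and independently. Iterating the above inequality gives $\mathbb{E}\log_b\deg(w_n)\ge n$, and Lemma \ref{drift} applies.
\end{proof}

Let $(V',\cC')$ be another Lorentzian action of degree $m$ of a subgroup of $\Gamma$, possibly over another field. Consider finite systems of strict polynomial inequalities with rational coefficients, in some scalar unknowns and in numbers of the form $(g_1A\cdots g_mA)$. We say that $V'$ is \emph{approximated} by $V$ if every such system which has a solution with $A\in\cC'$ also has one with $A\in\cC$. This relation is transitive. Schottky data, and strict upper bounds for the degrees of a finite set, are expressed by such systems.

The \emph{rank} of $y\in\cC$ is the largest $r$ with $(y^r\cdot L^{m-r})>0$. By \eqref{siu}, it does not depend on the base point, so it is $\Gamma$-invariant. Any product containing more than $r$ factors equal to $y$ vanishes.

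\begin{lemma}\label{domination}
Let $x,y\in\cC$. If $y$ and $x+y$ have the same rank $r\ge1$, then $x\le Cy$ for some $C\in R$.
\end{lemma}

\begin{proof}
Apply \eqref{siu} with $M=y+sL$ and $s>0$. As polynomials in $s$, the product $(M^m)$ has order exactly $m-r$ at $0$, and $(x\cdot M^{m-1})$ has order at least $m-r$. Let $s$ tend to $0$.
\end{proof}

\begin{prop}\label{reducible}
Assume that the action is not irreducible. Then there are a Lorentzian action $(V',\cC')$ of $\Gamma$ approximated by $V$, a subgroup $\Gamma_1$ whose index is bounded in terms of $m$, a $\Gamma_1$-invariant convex subcone $\cC_1\subseteq\cC'$, and an element $\Theta\in\cC_1$ of rank $r\in\{1,\dots,m-1\}$, such that every element of $\cC_1$ is at most a multiple of $\Theta$.
\end{prop}

\begin{proof}
Let $\mu$ be uniform on $S$, and let $\mu_n=\frac1n\sum_{j=1}^n\mu^{*j}$. By assumption, there are $x_n\in\cC$ and finite sets $E_n$ with
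\[
\|x_n\|=1,\qquad\mu_n(E_n)\ge\tfrac1{2m},\qquad((x_n)_{E_n}^m)<b^{-n}.
\]
In an ultrapower of $R$, let $\mathcal{O}$ be the valuation ring of elements bounded by a power of $b$. Its residue field $R'$ is real closed. Let $V'$ be the $R'$-vector space with basis the symbols $gL$ and $g\theta$, for $g\in\Gamma$, and let $\cC'$ be the cone they generate. To define a product of basis vectors, substitute $x_n$ for $\theta$. By \eqref{siu}, the resulting sequence defines an element of $\mathcal{O}$, and we take its residue. Any finite system of strict inequalities that holds in $V'$ holds in $V$ after lifting the scalars and substituting a suitable $x_n$. Hence $V'$ is Lorentzian, and it is approximated by $V$. We have $\|\theta\|=1$.

For $E\subseteq\Gamma$, let $r(E)$ be the maximal rank of $\theta_F$ over all finite subsets $F\subseteq E$. Let $\ol E:=\{h\mid r(E\cup\{h\})=r(E)\}$. We call the sets $\ol E$ \emph{flats}. If $F\subseteq E$ is finite of maximal rank, Lemma \ref{domination} shows that $\ol E$ is the set of all $h$ such that $h\theta$ is at most a multiple of $\theta_F$. Therefore $r(\ol E)=r(E)$, there are only countably many flats, an intersection of flats is a flat, and rank is strictly increasing on flats.

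The group $\Gamma$ acts by left translations on the compact space $\{0,1\}^\Gamma$ of its subsets. Let $\nu$ be the limit, along the same ultrafilter, of the measures $\sum_h\mu_n(h)\,\delta_{h^{-1}E_n}$. It is $\mu$-stationary, and $\nu\{E\mid1\in E\}\ge\frac1{2m}$. If $h_1,\dots,h_m$ lie in one translate of $E_n$, then $(h_1x_n\cdots h_mx_n)<b^{-n}$. So $\nu$-almost every $E$ has rank less than $m$.

The map $E\mapsto\ol E$ is Borel and equivariant. It sends $\nu$ to a stationary measure on a countable set. By the maximum principle, the atoms of largest mass form a finite invariant set. Removing them and repeating the argument, we see that the measure is invariant, and carried by finite orbits. For a subset $E\subseteq\Gamma$ with finite orbit, define its \emph{density} as the proportion of its translates that contain $1$. Density is finitely additive and translation invariant. We have found a flat of rank less than $m$, with finite orbit, and of density at least $\frac1{2m}$.

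It remains to bound the size of an orbit. Let $\delta_{m-1}=\frac1{2m}$ and $\delta_{j-1}=\delta_j^2/9$. Among flats with finite orbit, choose one, $E$, whose rank $r<m$ is minimal subject to having density at least $\delta_r$. Then $r\ge1$. Two distinct translates of $E$ meet in a set of density less than $\delta_{r-1}$. If there were $n=\lceil2/\delta_r\rceil$ distinct translates, their union would have density at least $n\delta_r-n^2\delta_{r-1}/2>1$. So the stabilizer $\Gamma_1$ of $E$ has index at most $3/\delta_1$. We let $\cC_1$ be the cone generated by $E\theta$, and $\Theta=\theta_F$, where $F\subseteq E$ is finite of rank $r$.
\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}}

We argue by induction on $m$. If $m=1$, all degrees equal $1$. Let $m\ge2$, and choose $L$ and $b$ as above.

First assume that $\log_b\deg$ is bounded. Then $b=2$, so degrees are bounded by an integer. By \eqref{siu}, so are the volumes $(A^m)$ for $A$ in the convex hull of $\Gamma L$. Choose $A$ in this hull so that all these volumes are at most $4(A^m)$. Then $(gA\cdot A^{m-1})\le((A+gA)^m)\le2^{m+2}(A^m)$ for all $g$, and the second conclusion holds.

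By Proposition \ref{irreducible}, we can now assume that we are in the situation of Proposition \ref{reducible}. Normalize $(\Theta^r\cdot L^{m-r})=1$. For $x=(x_1,\dots,x_r)\in\cC_1^r$ and $y=(y_1,\dots,y_{m-r})\in(\cC')^{m-r}$, let
\[
q_1(x)=(x_1\cdots x_r\cdot L^{m-r}),\qquad q_2(y)=(\Theta^r\cdot y_1\cdots y_{m-r}).
\]
We claim that
\begin{equation}\label{factor}
(x_1\cdots x_r\cdot y_1\cdots y_{m-r})=q_1(x)\,q_2(y).
\end{equation}
By adding small multiples of $\Theta$ to the $x_i$, and of $L$ to the $y_j$, we can assume that the left-hand side is positive. Fix all variables except $x_i$ and $y_j$, and let $q$ be the resulting bilinear form. Any $x_i,x_i'\in\cC_1$ span a totally isotropic subspace for $q$. If $q(x_i,\cdot)$ and $q(x'_i,\cdot)$ were independent, then $q$ would have signature $(2,2)$ on some subspace. So they are proportional. Thus changing $x_i$ multiplies the left-hand side of \eqref{factor} by a factor which is independent of each $y_j$. The claim follows by changing the $x_i$ to $\Theta$ one at a time.

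By \eqref{factor}, the group $\Gamma_1$ multiplies $q_1$ by a positive character, and $q_2$ by its inverse. After rescaling by roots of this character, we get Lorentzian actions of $\Gamma_1$ of degrees $r$ and $m-r$, with cones $\cC_1$ and $\cC'$. We call them the two \emph{blocks}. The rescaling is trivial on $[\Gamma_1,\Gamma_1]$.

Define a form on the cone $\cC_1\times\cC'$ by
\[
((x_1,y_1)\cdots(x_m,y_m)):=\lim_{\tau\to\infty}\tau^{-r}((\tau x_1+y_1)\cdots(\tau x_m+y_m)).
\]
This gives a Lorentzian action of $\Gamma_1$, which is approximated by $V'$, hence by $V$. We call it the \emph{product action}. Let $A_1,A_2$ be base points of the blocks. By \eqref{factor}, the degree of $g\in[\Gamma_1,\Gamma_1]$ at $(A_1,A_2)$ is
\begin{equation}\label{product}
\tfrac rm\deg_{A_1}(g)+\tfrac{m-r}m\deg_{A_2}(g).
\end{equation}

If both blocks satisfy the second conclusion of the theorem, we intersect the two finite index subgroups. By \eqref{product}, the product action satisfies the second conclusion. So does $V$, after increasing $C$ by $1$.

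Otherwise, by induction, one block has an expanding subgroup $\Phi$, at some scale $b_1$. We can assume that $\Phi\subseteq[\Gamma_1,\Gamma_1]$. Apply the induction hypothesis to the action of $\Phi$ on the other block. We get a rank two subgroup $\Phi'\subseteq\Phi$ which either is expanding there at some scale $b_2$, or has generators of degree at most $C$ at some base point. In the latter case, let $b_2=2$. By \eqref{product}, the group $\Phi'$ is expanding for the product action, at scale $\max(b_1,b_2)$. So the product action has a Schottky datum, and so does $V$.\qed

\section{Groups that almost fix a nef and big class}\label{sec-3}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic zero.

\begin{de}
A \emph{frame} for a group $\Lambda\subseteq\Bir(X)$ consists of a $\Lambda$-invariant fibration $X\dashrightarrow Z$ with $\dim Z<\dim X$, and a $\Q$-factorial model $W$ of its geometric generic fibre, such that every element of $\Lambda$ extends to an automorphism of the function field of $W$ that preserves $\Div(W)$. The \emph{rank} of the frame is the Picard number of $W$.
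\end{de}

\begin{theo}\label{margulis}
For every $d$ there are $\epsilon_0>0$ and $\rho_0$ with the following property. Let $X$ be uniruled of dimension $d$, and let $T\subseteq\Bir(X)$ be finite and symmetric. Assume that there is a nef and big Cartier b-divisor $\bA$ such that $(1+\epsilon_0)\bA-s^*\bA$ is pseudoeffective for all $s\in T$.\\
Then $\langle T\rangle$ has a frame of rank at most $\rho_0$.
\end{theo}

\subsection{Adjoint divisors}

\begin{de}
Let $0<\epsilon\le1$. An \emph{$\epsilon$-adjoint divisor} is a b-divisor $\bD=\bK+\bB+\bM$, where $\bB$ has coefficients in $[0,1-\epsilon]$, and $\bM$ is nef and Cartier. A \emph{decomposition} of $\bD$ is an equality $\bD=\bP+\bN$, with $\bP$ semiample and Cartier, and $\bN\ge0$. Its \emph{log discrepancy} is the function $a(E):=1-\bB(E)+\bN(E)\ge\epsilon$.
\end{de}

We will repeatedly turn generalized pairs into ordinary pairs, as follows. Let $(Y,B+M_Y)$ be generalized klt, with $\bM$ nef and big, and with log discrepancy function $a'$. On a resolution, write $\bM$ as an ample divisor plus an arbitrarily small effective one, and choose a general member of the ample part. This gives a boundary $\Delta\ge B$ with $\Delta\sim_\Q B+M_Y$ and $a'/2\le a(\cdot\,;Y,\Delta)\le a'$. We say that $\Delta$ \emph{represents} $B+M_Y$.

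A decomposition is \emph{fibred} if $\bP\sim_\Q\ol{f^*D}$, where $f:X_1\to Z$ is a contraction from a $\Q$-factorial model on which $\bN$ vanishes, $\dim Z<\dim X$, and $D$ is ample. In this case, $a$ is the log discrepancy function of the generalized pair $(X_1,B_{X_1}+M_{X_1})$.

\begin{lemma}\label{threshold}
Assume that $\bD$ is pseudoeffective, that $\bK$ is not, and that $\bM$ is big. Let $\lambda$ be minimal such that $\bD_\lambda:=\bK+\lambda(\bB+\bM)$ is pseudoeffective. Then $\lambda\in(0,1]$ is rational, and $\bD_\lambda$ has a fibred decomposition.
\end{lemma}

\begin{proof}
Let $Y_0$ be a smooth model which determines $\bM$, and on which $B_{Y_0}$ has simple normal crossings. Let $Y\to Y_0$ be a log resolution containing the finitely many divisors $E$ with $a(E;Y_0,B_{Y_0})<1$. Let $\lambda$ be the pseudoeffective threshold computed on $Y$. By (B1), it is rational, and the trace $D_{\lambda,Y}$ has a good minimal model $X_1$. This trace is not big, so its ample model $Z$ has smaller dimension.

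Let $\bP=\ol{D_{\lambda,X_1}}$. Then $\bP\le\bD_\lambda$ along $\Div(Y)$. Since $\bP$ is nef, we get $\bP\le\ol{P_{Y_0}}\le\ol{D_{\lambda,Y_0}}$. For $E\notin\Div(Y)$, we have
\[
\bD_\lambda(E)-\ol{D_{\lambda,Y_0}}(E)=a(E;Y_0,\lambda B_{Y_0})-1+\lambda\bB(E)\ge0.
\]
So $\bP\le\bD_\lambda$ everywhere. In particular, $\lambda$ is also the threshold for the b-divisor.
\end{proof}

In the next two lemmas, $\bM$ is big, and we are given a fibred decomposition of $\bD$ with $\dim Z>0$. We say that $E$ \emph{lies over} a divisor $P$ over $Z$ if $\ord_E$ restricts to $m_E\ord_P$ on $k(Z)$, for some $m_E>0$.

\begin{lemma}\label{contract}
Let $U$ be an open subset of a model of $Z$, and let $h:Y\to U$ be a contraction, where $Y$ is smooth and birational to $X$. Let $(Y,\Delta)$ be klt, with $\Delta$ big over $U$, and with $K_Y+\Delta\sim_\Q h^*D'+R$ for some $R\ge0$. Assume that the horizontal components of $R$ are exceptional over $X_1$. Assume also that over every prime divisor of $U$ lies a prime divisor of $Y$ which is not in $R$.\\
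Then the minimal model program of $(Y,\Delta)$ over $U$ contracts $R$.
\end{lemma}

\begin{proof}
A function with poles only along $R$ is constant on the generic fibre of $f$. So it comes from $U$, where it has no poles. The same holds over open subsets of $U$, whence $h_*\mathcal{O}(mR)=\mathcal{O}_U$ for all divisible $m$. On the minimal model given by (B1), the image of $mR$ is free over $U$ and has the same sections. It is therefore zero.
\end{proof}

\begin{lemma}\label{descent}
For every divisor $P$ over $Z$, let $\bN_Z(P):=\inf\bN(E)/m_E$ and $a_Z(P):=\inf a(E)/m_E$, where $E$ ranges over the divisors lying over $P$. Then the first infimum is attained. There is $\epsilon'=\epsilon'(\dim X,\epsilon)>0$ such that $\bD_Z:=\ol D+\bN_Z$ is $\epsilon'$-adjoint, and this decomposition has log discrepancy $a_Z$.
\end{lemma}

\begin{proof}
The function $\bN_Z$ vanishes on $\Div(Z)$, so it has finite support on every model. The discriminant b-divisor has coefficients $1-a_Z(P)$. In view of (B5), it is enough to show that the infimum is attained, and that $\epsilon'\le a_Z(P)-\bN_Z(P)\le1$. The upper bound follows from $a(E)\le\bN(E)+1$.

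Let $Y$ be a resolution of $X_1$ which determines $\bM$, and has a morphism $h$ to a smooth model of $Z$ containing $P$. We can assume that the supports of $B_Y$, $N_Y$ and $h^*P$ together have simple normal crossings. Restrict to an open set $U$ meeting $P$, over which all vertical components of these divisors dominate $P$. Let $t$ be the minimum of $\bN(E)/m_E$ over the components of $h^*P$, and let $R=N_Y-th^*P\ge0$.

The sub-pair $(Y,B_Y-R)$ is sub-klt, and its log discrepancy at a divisor $E$ lying over $P$ is $a(E)-tm_E$. If $\bN(E)<tm_E$, this number is less than $1$, which happens for finitely many $E$ only. So the infimum is attained. After enlarging $Y$, we have $t=\bN_Z(P)$.

Let $\Delta$ represent $B_Y+M_Y$. It is $\frac\epsilon2$-lc, and $K_Y+\Delta\sim_\Q h^*(D+tP)+R$. Lemma \ref{contract} gives an $\frac\epsilon2$-lc pair that is crepant to $(Y,\Delta-R)$, and satisfies the assumptions of (B4). Hence
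\[
a(E)-tm_E\ge a(E;Y,\Delta-R)\ge\epsilon'm_E
\]
for all $E$ lying over $P$.
\end{proof}

\begin{lemma}\label{uniform}
For all $n,r,\epsilon,\epsilon_1$, there are $C,\eta_0>0$ with the following property. Let $\bD=\bP+\bN$ be a decomposition of an $\epsilon$-adjoint divisor in dimension $n$. Let $W$ be a $\Q$-factorial $\epsilon_1$-lc model, with a very ample divisor $H$ such that $H^n\le r$ and $\deg D_W\le\eta_0$.\\
Then $\ord_E(Q)\le C\deg(Q)\,a(E)$ for all effective divisors $Q$ on $W$ and all $E$.
\end{lemma}

\begin{proof}
Let $\ell(E)=a(E;W,0)$. By (B2), we have $\ord_E(Q)\le C_0\deg(Q)\ell(E)$, so it is enough to bound $\ell/a$. Let $\bF=\ol{D_W}-\bP$. Since $\bP$ is semiample, we have
\begin{equation}\label{F}
0\le\bF\le\ol{Q_0}\qquad\text{for some effective }Q_0\sim_\Q D_W.
\end{equation}
So $\bF\le C_0\eta_0\ell$. The generalized pair $(W,B_W+M_W)$ has log discrepancy $a-\bF$.

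Let $t\in(0,\frac12]$ be rational, and assume that $C_0\eta_0\le t$. The generalized pair $(W,(1-t)(B_W+M_W)+H)$, in which $\ol H$ belongs to the nef part, has log discrepancy
\[
t\ell+(1-t)(a-\bF)\in[\epsilon/2,\ t\ell+a].
\]
Let $\Delta$ represent its boundary. Then $(W,\Delta)$ is $\frac\epsilon4$-lc, and $\deg\Delta$ is bounded. By (B2),
\[
\ell(E)=a(E;W,\Delta)+\ord_E(\Delta)\le C_1\,a(E;W,\Delta)\le C_1(t\ell(E)+a(E)),
\]
where $C_1\ge1$ does not depend on $t$. Taking $t\le1/(2C_1)$ gives $\ell\le2C_1a$.
\end{proof}

\subsection{A boundedness result}

A covering curve $c$ of $X$ is \emph{negative} if $\bK_Z\cdot c\le-1$ for every fibration $X\dashrightarrow Z$ that does not contract $c$, including the identity. If $c$ is negative, then so are its images under such fibrations, and under birational maps.

\begin{lemma}\label{negative}
Let $\bA$ be nef, big and Cartier, with $\bK+\bA$ pseudoeffective. Then every covering curve $c$ with $(\bK+\bA)\cdot c=0$ is negative.
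\end{lemma}

\begin{proof}
Realize the fibration as a morphism $\pi:Y\to Z$ between smooth models adapted to $c$, where $Y$ determines $\bA$. Let $H$ be ample on $Z$. For small rational $t>0$, there is a klt boundary $\Delta\sim_\Q A_Y-t\pi^*H$. By (B1), some multiple of $K_Y+A_Y$ is effective, so the sheaves in (B6) are nonzero. Weak positivity shows that for every rational $\eta>0$, some multiple of $K_{Y/Z}+\Delta+\eta\pi^*H$ has a nonzero section outside the preimage of a subset of $Z$ of codimension at least $2$. The curve $c$ avoids this preimage, so $(K_{Y/Z}+\Delta)\cdot c\ge0$. Hence the integer $K_Z\cdot c$ is at most $-tH\cdot c<0$.
\end{proof}

\begin{prop}\label{bounded}
For all $n,\epsilon$ there are $r,\delta_0>0$ with the following property. Let $\bD$ be a pseudoeffective $\epsilon$-adjoint divisor in dimension $n\ge 1$, and let $\delta\le\delta_0$ be rational. Assume that there is a connecting set of negative curves $c$ with $\bD\cdot c<\delta$.\\
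Then there is a $\Q$-factorial $\frac\epsilon4$-lc model $W$, with a very ample divisor $H$ such that $H^n\le r$ and $\deg D_W\le r\delta$.
\end{prop}

\begin{proof}
We argue by induction on $n$. Finitely many of the curves are connecting, so we can add a small ample divisor to $\bM$, and assume that $\bM$ is big. Let $\lambda$ be as in Lemma \ref{threshold}. Since $\bD_\lambda=\lambda\bD+(1-\lambda)\bK$, our curves satisfy
\[
0\le\bD_\lambda\cdot c<\delta-(1-\lambda).
\]
So $1-\lambda\le\delta$. On a model with $H^n$ bounded, $\deg(-K_W)$ is bounded from above. It is therefore enough to prove the conclusion for $\bD_\lambda$, and we can assume that $\bD$ has a fibred decomposition. If $Z$ is a point, we take $W=X_1$, and apply (B3) to a boundary representing $B_{X_1}+M_{X_1}$.

Assume that $\dim Z>0$. The curves that are not contracted by $f$ give a connecting set of negative curves of $Z$. By the definition of $\bN_Z$, they satisfy $\bD_Z\cdot c\le\bD\cdot c<\delta$. By Lemma \ref{descent} and the induction hypothesis, there is a $\Q$-factorial $\frac{\epsilon'}4$-lc model $U$ of $Z$, with a very ample divisor $H_U$ of bounded volume, on which the trace $D_U$ of $\bD_Z$ has degree at most $\eta$. Here $\eta$ is a bounded rational multiple of $\delta$.

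Let $Q\sim_\Q\eta H_U-D_U$ be effective, and let $\bF:=\ol{D_U+Q}-\ol D$. This is an effective Cartier b-divisor, and $\bF(P)\ge\bN_Z(P)$ for all $P\in\Div(U)$. As in \eqref{F}, it is bounded above by an effective divisor in the class $\eta H_U$. For $\delta_0$ small, Lemma \ref{uniform} gives $\bF\le a_Z/2$. The pullback of $\bF$ to $X$, which we still denote by $\bF$, thus satisfies $\bF\le a/2$.

Let $Y$ be a resolution of $X_1$ with a morphism $h:Y\to U$, which determines $\bM$ and $\bF$, and on which the supports of $B_Y,N_Y,F_Y$ together have simple normal crossings. We can assume that for every $P\in\Div(U)$, the model $Y$ contains a divisor computing $\bN_Z(P)$. This is automatic when $P\in\Div(Z)$, so only finitely many $P$ are concerned. Write $N_Y-F_Y=R-R'$, where $R,R'$ are effective without common component. Then
\[
K_Y+(B_Y+R')+M_Y\sim_\Q\eta\,h^*H_U+R.
\]
Every coefficient of $B_Y+R'$ is either $\bB(E)$ or $1-a(E)+\bF(E)$, so it is at most $1-\epsilon/2$. Let $\Delta$ be the sum of a boundary representing $B_Y+R'+M_Y$ and half the pullback of a general member of $|H_U|$. Then $(Y,\Delta)$ is $\frac\epsilon4$-lc.

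By Lemma \ref{contract}, its minimal model $h':W\to U$ contracts $R$. On $W$, we have $K_W+\Delta_W\sim_\Q(\eta+\frac12)h'^*H_U$. By (B3), there is a very ample divisor $H$ on $W$ such that $H^n$ and $\deg h'^*H_U$ are bounded. Finally, $\eta\,h'^*H_U-D_W$ is equivalent to the image of $R'$, so $\deg D_W\le\eta\deg h'^*H_U$.
\end{proof}

\subsection{Proof of Theorem \ref{margulis}}

We can assume that $1\in T$. All constants below depend only on $d$. By Lemma \ref{threshold}, after rescaling $\bA$, the $1$-adjoint divisor $\bD=\bK+\bA$ has a fibred decomposition $\bP+\bN$. By (B3), the geometric generic fibre of $f$ has a very ample divisor of bounded volume. A generic curve section of this fibre is a covering curve $c$ of $X$, all of whose divisors $E_p$ lie on $X_1$. It satisfies $\bD\cdot c=0$ and $\bA\cdot c=-\bK\cdot c\le C_0$. For every covering curve $\gamma$ and every $g\in T^j$, our assumption gives
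\begin{equation}\label{translate}
\bD\cdot g\gamma\le\bD\cdot\gamma+((1+\epsilon_0)^j-1)\,\bA\cdot\gamma.
\end{equation}

\paragraph*{The fibration.}
Let $F_j$ be the field of functions that are constant along all the curves $gc$ with $g\in T^j$. These are decreasing closed subfields, and $F_0\ne k(X)$. So $F_j=F_{j+1}$ for some $j\le d$. This field is then $T$-invariant, and it defines an invariant fibration. Let $X'$ be its geometric generic fibre, of dimension $n\ge1$. Extend the elements of $T$ to automorphisms of the function field of $X'$, and make the resulting finite set symmetric.

For $g\in T^j$, the curve $gc$ gives covering curves of $X'$, one for each embedding of $\ol{F_j}$ into $\Omega$ over $F_j$. Together, these curves are connecting, by Galois descent and the definition of $F_j$. Each of them is the image, under an extension of $g$, of a curve $c'$ with $\bD\cdot c'=0$. So they are negative, by Lemma \ref{negative} applied to $X'$.

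We now replace $X$ by $X'$, and $T$ by the set of extensions. Inequality \eqref{translate} remains true. The pseudoeffective threshold of $\bA$ is still $1$, because $\bD\cdot c'=0$, so $\bD$ again has a decomposition $\bP+\bN$. Its log discrepancy is $a=1+\bN$. Let $\delta>0$ be a small rational number, to be fixed below. If $\epsilon_0$ is small enough, then \eqref{translate} and Proposition \ref{bounded} give a $\Q$-factorial $\frac14$-lc model $W$, with $H^n\le r$ and $\deg D_W\le r\delta$. In particular, $\deg A_W$ is bounded.

\paragraph*{Divisors along which $\bN$ is small.}
We claim that there are $\eta_1>0$ and $\rho_0$ with the following property, provided that $\delta$ is small enough. Let $\mathcal{E}$ be the set of divisors $E\notin\Div(W)$ with $\bN(E)\le\eta_1$. Then every subset of $\mathcal{E}$ can be extracted on a $\Q$-factorial model of Picard number at most $\rho_0$. In particular, $|\mathcal{E}|\le\rho_0$.

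By Lemma \ref{uniform} and \eqref{F}, the generalized pair $(W,A_W)$ has log discrepancy between $a/2$ and $a$. Let $\Delta_0$ represent $A_W$, so that $a/4\le a(\cdot\,;W,\Delta_0)\le a$. There is an effective Cartier divisor $Q_1$ of bounded degree that contains the singular locus of $W$: take a partial derivative of the equation of a general projection of $W$ to a hypersurface, or $Q_1=0$ if $W$ is a linear space. Let $Q_2=\Delta_0+Q_1$.

If $\eta_1\le\frac12$, then $\ord_E(Q_2)\ge\frac12$ for all $E\in\mathcal{E}$. This is clear if the centre of $E$ lies in the singular locus. Otherwise $a(E;W,0)\ge2$, so $\ord_E(\Delta_0)\ge2-a(E)\ge\frac12$.

Let $t$ be rational with $\delta\le t$. There is an effective divisor $Q_3\sim_\Q C_2tH-(D_W+tQ_2)$, where $C_2$ is a constant. Let $\Delta=\Delta_0+tQ_2+Q_3$. The degree of $tQ_2+Q_3$ is at most a constant multiple of $t$. By Lemma \ref{uniform}, we can fix $t<\min(1,1/C_2)$, depending only on $d$, so that $(W,\Delta)$ is $\frac18$-lc. We have $K_W+\Delta\sim_\Q C_2tH$. Let $\eta_1=t/4$. Every $E\in\mathcal{E}$ satisfies
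\[
a(E;W,\Delta)\le1+\eta_1-t/2<1.
\]
The claim now follows from (B1), and from the birational case of (B3) applied to the crepant pullback of $(W,\Delta)$.

\paragraph*{The invariant model.}
Let $\gamma$ be a generic curve section of $(W,H)$. It meets every $E\in\Div(W)$, so $\bN(gE)\le\bD\cdot g\gamma$. Moreover $\bD\cdot\gamma\le r\delta$, and $\bA\cdot\gamma$ is bounded. Choose first $\delta$, and then $\epsilon_0$, so small that \eqref{translate} gives $\bN(gE)\le\eta_1$ for all $g\in T^{\rho_0+1}$.

The sets $\Sigma_j=\bigcup_{g\in T^j}g\Div(W)$ increase with $j$, and for $j\le\rho_0+1$ they are contained in $\Div(W)\cup\mathcal{E}$. Hence $\Sigma_j=\Sigma_{j+1}$ for some $j\le\rho_0$, and this set is $T$-invariant. Extracting $\Sigma_j\smallsetminus\Div(W)$ gives the required frame.\qed

\section{The inductive argument}\label{sec-4}

Theorem \ref{main} follows from the next statement, because $X$ and the generators of $G$ are defined over a finitely generated field.

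\begin{theo}\label{fields}
Let $\mathbb{K}$ be a finitely generated field of characteristic zero. Then every slow subgroup $G\subseteq\Aut(\mathbb{K})$ is virtually nilpotent.
\end{theo}

We argue by induction on the transcendence degree of $\mathbb{K}$. If it is zero, then $G$ is finite. Otherwise, let $K$ be maximal among the proper closed subfields of $\mathbb{K}$ that are $G$-invariant. Let $G_K$ be the kernel of the action on $K$. By induction, $G/G_K$ is virtually nilpotent. In view of Theorem \ref{solvable}, it is enough to show that $G$ is virtually solvable.

Let $F$ be a smooth projective $K$-variety with function field $\mathbb{K}$. Let $d\ge1$ be its dimension, and let $\bL$ be an ample divisor on $F$, viewed as a b-divisor. Write $\ol F=F_{\ol K}$. By Galois descent, we have the following property.
\begin{itemize}
\item[$(\ast)$] The only closed subfields between $\ol K$ and $\ol K(F)$ that are preserved by all extensions of all elements of $G$ are $\ol K$ and $\ol K(F)$.
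\end{itemize}
Applying this to the maximal rationally connected fibration shows that $\ol F$ is either non-uniruled or rationally connected.

\subsection{The representation attached to a frame}

Let $W$ be a frame for a group $\Lambda\subseteq G_K$ acting on $\ol F$. Let $V_W\subseteq N^1(W)_\R$ be the span of the traces of the Cartier b-divisors of $F$ that are defined over $K$. Pseudo-automorphisms of $W$ preserve numerical equivalence, so the action of $\Lambda$ on these b-divisors induces a representation $\rho_W:\Lambda\to\GL(V_W)$. It preserves a lattice. It also preserves the cone of pseudoeffective classes, which is closed, contains no line, and has $L_W$ in its interior. We record two consequences.

\begin{itemize}
\item If the orbit of $L_W$ under $\langle g\rangle$ is bounded, then $\rho_W(g)$ has finite order. By Siu's inequality, this is the case when $\langle g\rangle$ is a bounded subgroup of $\Bir(\ol F)$.
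\item Let $c_W$ be a generic curve section of $W$, viewed as a covering curve of $\ol F$. If $\rho_W(g)=1$, then $g^*\bL\cdot c_W=\bL\cdot c_W$. The functions constant along $c_W$ are those that come from the base of the frame. So if the function fields of the bases of finitely many frames intersect in $\ol K$, Lemma \ref{chains} shows that the common kernel of their representations is bounded.
\end{itemize}

We can now deal with the case where $\ol F$ is not uniruled. Let $W$ be a quasi-minimal model. By (B8), all extensions of elements of $G$ preserve $\Div(W)$, so $\rho_W$ is defined on the whole of $G$. Its image is slow and linear, hence virtually nilpotent. The group $G_K\cap\ker\rho_W$ is bounded, hence virtually abelian. So $G$ is virtually solvable.

From now on, we assume that $\ol F$ is rationally connected.

\subsection{A normal subgroup of the limit group}

The group $G$ acts on the set of divisors over $F$, and each of its elements moves only finitely many elements out of $\Div(F)$. Since $G$ is finitely generated, only finitely many orbits meet both $\Div(F)$ and its complement. Let $\Sigma_G$ be the union of all orbits that meet $\Div(F)$, and have only finitely many elements outside $\Div(F)$. Then $\Sigma_G\smallsetminus\Div(F)$ is finite. So the quotient $\Cl(\Sigma_G)$ of the $\Q$-vector space with basis $\Sigma_G$ by the span of the principal divisors is finite-dimensional. Let $G_1\subseteq G_K$ be the subgroup acting trivially on $\Cl(\Sigma_G)$. Since slow linear groups are virtually nilpotent, so is $G/G_1$.

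\begin{prop}\label{almost-fixed}
There is a normal subgroup $\cN$ of $G^*$, contained in $G_1^*$, such that $G^*/\cN$ is virtually nilpotent and the following holds. For every finite symmetric set $T\subseteq\cN$ and every $\epsilon>0$, almost surely there is a nef and big Cartier b-divisor $\bA$ on $F$ such that $(1+\epsilon)\bA-s^*\bA$ is pseudoeffective for all $s\in T_i$.
\end{prop}

\begin{proof}
The group $G$ preserves intersection numbers over $K$. So it has a Lorentzian action of degree $d$ on the real numerical classes of Cartier b-divisors of $F$. The ultrapower of this action is a Lorentzian action of $G^*$, over an ultrapower of $\R$. A Schottky datum for $G^*$ would almost surely give a Schottky datum for $G$, made of words of bounded length in $S_i$. This is impossible, by Lemma \ref{free} and the choice of $S_i$.

By Theorem \ref{dichotomy}, every finitely generated subgroup of $G^*$ thus has a morphism to the symmetric group on $J$ letters, whose kernel satisfies the second conclusion of that theorem. Taking a limit along an ultrafilter that refines the directed set of these subgroups, we get a morphism defined on $G^*$. Let $G_0$ be its kernel, and let $\cN=[G_0,G_0]\cap G_1^*$. Then $G^*/\cN$ is virtually nilpotent, and every finite subset of $\cN$ has degrees at most $C$ at some base point.

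We can assume that $1\in T$. Let $n$ be a large integer. Almost surely, $T_i^n$ has degrees at most $C$ at some base point. By submultiplicativity and \eqref{siu}, the degrees at $\bL$ of the elements of $T_i^j$ are $O((\kappa C)^{j/n})$ as $j\to\infty$. Let $\mu$ be uniform on $T_i$, and let
\[
\bA_j=\sum_g\mu^{*j}(g)\,g^*\bL.
\]
By the Khovanskii--Teissier inequalities, $\vol(\bL)\le\vol(\bA_j)=O((\kappa C)^{dj/n})$. So for some $j$, we have $\vol(\bA_{j+1})\le(2\kappa C)^{d/n}\vol(\bA_j)$. Now $\bA_{j+1}$ is the average of the classes $s^*\bA_j$, and every mixed product of these classes is at least $\vol(\bA_j)$. Expanding $\vol(\bA_{j+1})$, we get
\[
(s^*\bA_j\cdot\bA_j^{d-1})\le\Big(1+|T|^d\big((2\kappa C)^{d/n}-1\big)\Big)\vol(\bA_j)
\]
for all $s\in T_i$. For $n$ large, (B7) gives the conclusion.
\end{proof}

\begin{prop}\label{structure}
Let $T\subseteq\cN$ be finite. Almost surely, the group $\Lambda=\Lambda_i(T)$ has at most $d$ frames of rank at most $\rho_0$, such that the direct sum $\rho$ of their representations has bounded kernel and virtually nilpotent image.
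\end{prop}

\begin{proof}
By Proposition \ref{almost-fixed} and Theorem \ref{margulis}, almost surely $\Lambda$ has a frame of rank at most $\rho_0$. Let $\mathbb{F}(\Lambda)$ be the intersection of the function fields of the bases of all such frames. It is a proper closed subfield of $\ol K(F)$, which is Galois invariant and increases with $\Lambda$. If $T$ is saturated for its transcendence degree, then \eqref{saturated} and $(\ast)$ show that $\mathbb{F}(\Lambda)=\ol K$. Since every $T$ is contained in a saturated set, this holds for all $T$. So there are at most $d$ frames whose bases have no nonconstant function in common, and then $\ker\rho$ is bounded.

Let $W$ be one of these frames. Take $\bA$ as in Proposition \ref{almost-fixed}, with $\epsilon$ small. Let $\mathcal{B}\subseteq V_W$ be the set of all $v$ such that $A_W+v$ and $A_W-v$ are pseudoeffective. It is a symmetric convex body. Each generator of $\Lambda$, and its inverse, has determinant $\pm1$ and sends $\mathcal{B}$ into $(1+\epsilon)\mathcal{B}$. So it multiplies the quadratic form $\xi\mapsto\int_{\mathcal{B}}\xi(v)^2\,dv$ on $V_W^*$ by at most $(1+\epsilon)^{\rho_0+2}$. The group $\rho_W(\Lambda)$ is discrete, so it is virtually nilpotent, by the classical Margulis lemma in the symmetric space of $\GL(V_W)$.
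\end{proof}

Let $\mathbb{H}(\Lambda)$ be the identity component of the Zariski closure of $\ker\rho$. Every bounded subgroup of $\Lambda$ has torsion image under $\rho$, hence finite image. Therefore $\mathbb{H}(\Lambda)$ does not depend on the frames, and it increases with $\Lambda$. It is defined over $K$.

\subsection{Proof of Theorem \ref{fields}}

\paragraph*{First case: for some $T$, the group $\mathbb{H}(\Lambda_i(T))$ is almost surely nontrivial.}
We enlarge $T$ several times, using the bounds recalled at the end of Section \ref{sec-tools}. First saturate $T$ for the dimension of the quotient of $\mathbb{H}$ by its solvable radical. For larger sets $T$, the radical then increases with $\Lambda$. Next saturate $T$ for the derived length of the radical.

Assume that this length is zero. By \eqref{saturated}, the semisimple group $\mathbb{H}$ is almost surely normalized by $G$. So $G$ acts semilinearly on its Lie algebra, which is a finite-dimensional $K$-vector space of derivations of $\mathbb{K}$. By Lemma \ref{semilinear}, the image of $G$ is virtually solvable. This is impossible, because a subgroup of $G_K$ is Zariski dense in $\mathbb{H}$.

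So the radical is nontrivial. Let $\mathbb{A}$ be the last nontrivial term of its derived series. It is connected and abelian, and for larger sets $T$ it increases with $\Lambda$. Saturate $T$ for the dimension of the general orbit of $\mathbb{A}$. By \eqref{saturated} and $(\ast)$, almost surely $\mathbb{A}$ has no nonconstant invariant function. So it has a dense orbit, and $\dim\mathbb{A}=d$. The same holds for all larger sets $T$, whence $G$ almost surely normalizes $\mathbb{A}$.

By Lemma \ref{semilinear}, the image of $G$ acting on the Lie algebra of $\mathbb{A}$ is virtually solvable. The kernel of this action lies in $G_K$ and centralizes $\mathbb{A}$. Since $\mathbb{A}$ is abelian with a dense orbit, it is its own centralizer in $\Bir(\ol F)$. Hence $G$ is virtually solvable.

\paragraph*{Second case: for all $T$, the group $\mathbb{H}(\Lambda_i(T))$ is almost surely trivial.}
Then $\ker\rho$ is finite. So $\Lambda=\Lambda_i(T)$ is virtually nilpotent, and its Hirsch length is at most $(d\rho_0)^2$. Saturate $T$ for the Hirsch length. By \eqref{saturated}, almost surely $\Lambda$ is commensurable with $s\Lambda s^{-1}$ for all $s\in S_i$.

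Let $\Sigma(\Lambda)$ be the union of the infinite $\Lambda$-orbits of divisors over $F$ that have only finitely many elements outside $\Div(F)$. This set only depends on the commensurability class of $\Lambda$, so it is $G$-invariant. Since $\Lambda$ is finitely generated, $\Sigma(\Lambda)\smallsetminus\Div(F)$ is finite. Hence $\Sigma(\Lambda)\subseteq\Sigma_G$.

Let $W$ be a frame for $\Lambda$, and let $g\in\Lambda$. Restriction of valuations gives a finite-to-one map from $\Div(W)$ to the set of divisors over $F$. Its image is $\Lambda$-invariant, and has only finitely many elements outside $\Div(F)$. So each element of the image either lies in $\Sigma_G$, or has finite $\Lambda$-orbit.

Since $g\in G_1$, the b-divisor $g\bL-\bL$ is $\Q$-linearly equivalent to one that vanishes along $\Sigma_G$. Therefore $v=\rho_W(g)L_W-L_W$ is a combination of prime divisors of $W$ that are periodic under an extension of $g$. Choose $n$ so that $\rho_W(g^n)$ fixes $v$. It then fixes $v'=\rho_W(g^n)L_W-L_W$, and the classes
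\[
\rho_W(g^{nj})L_W=L_W+jv'\qquad(j\in\Z)
\]
are all pseudoeffective. This forces $v'=0$, so $\rho_W(g)$ has finite order. Thus $\rho(\Lambda)$ is a torsion group preserving a lattice, and $\Lambda$ is finite.

Every finite subset of $\cN$ is contained in a saturated one, so all the groups $\Lambda_i(T)$ are almost surely finite. By (B8), their orders are bounded. Hence $\cN$ is finite, and $G^*$ is virtually nilpotent. By Lemma \ref{limit-nilpotent}, so is $G$.\qed

\section{Applications}\label{sec-5}

If two elements of $S^N$ freely generate a semigroup, then $|S^{Nn}|\ge2^n$ for all $n$. So the growth rates in Theorem \ref{main} are at least $2^{1/N}$. Taking for $X$ a projective space gives the following statement.

\begin{cor}
Let $k$ be a field of characteristic zero, and let $n\ge1$. Every finitely generated subgroup of the Cremona group $\Bir(\mathbb{P}^n_k)$ is virtually nilpotent or has uniform exponential growth. In particular, Wilson's groups do not embed in any Cremona group over $k$.
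\end{cor}

The theorem also applies to groups that do not act on any given variety over a field, for example to groups of automorphisms of $\Z[x_1,\dots,x_n]$ or of its localizations. More generally, applying Theorem \ref{fields} to a field of fractions gives the following.

\begin{cor}
Let $A$ be an integral domain of characteristic zero whose field of fractions is finitely generated. Every finitely generated group of ring automorphisms of $A$ is virtually nilpotent or has uniform exponential growth.
\end{cor}

Our induction uses the fact that the group induced on the base of a fibration is virtually nilpotent, and not merely virtually solvable. This is why we obtain free semigroups. For linear groups, one also gets free groups \cite{BG08}.

\begin{question}
In Theorem \ref{main}, if $G$ is not virtually solvable, can the two short words be chosen to generate a free group? Does the theorem hold in positive characteristic? Section \ref{sec-2} applies there without change, but Section \ref{sec-3} does not.
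\end{question}

\end{document}
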